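\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{The $\alpha$-ensembles with $W$ channels: from Dyson's disordered chain to Painlev\'e I at the edge of random band matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Gaussian $\alpha$-ensemble and Dyson's type I chain are tridiagonal matrices with i.i.d.\ entries whose densities of states are known in closed form. We show that both remain exactly solvable when the entries are replaced by $W\times W$ random matrices, for every $W$. The resulting family contains the Gaussian block band matrix, or one-dimensional Wegner orbital model. Its density of states is a derivative of the logarithm of a $W$-fold integral, which in the complex case is a Painlev\'e IV $\tau$-function. We use this to solve the spectral edge of one-dimensional band matrices. For complex Hermitian Gaussian band matrices with a general variance profile, the density of states on the edge scale $W^{-4/5}$ converges to $\pi^{-1}\Im w$, where $w$ is a tritronqu\'ee solution of the first Painlev\'e equation.
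\end{abstract}

\section{Introduction}

A Gaussian band matrix is a Hermitian matrix $H=[H_{xy}]_{x,y\in\Z}$ with centred Gaussian entries satisfying
\begin{equation}\label{cov}
\E\,H_{xy}H_{uv}=s(x-y)\,\delta_{xv}\delta_{yu},\qquad s(x)=\frac{f(x/W)}{\sum_{y}f(y/W)} .
\end{equation}
The profile $f\ge0$ is taken to be even, bounded, piecewise continuous and compactly supported, with positive integral. The density of states $\mu$ is the $N\to\infty$ limit of the mean normalised eigenvalue counting measure of an $N\times N$ principal block. As the band width $W$ grows, $\mu$ tends to the semi-circle law on $[-2,2]$ \cite{BMP91}. Bulk corrections have been studied by supersymmetric transfer operators \cite{SS16,DLS21}.

For a full Gaussian unitary matrix, the rounding of the semi-circle at its edge is described by the explicit profile ${\rm Ai}'(y)^2-y\,{\rm Ai}(y)^2$. For band matrices the rounding takes place on the scale $W^{-4/5}$ and the profile is different. This scale was found diagrammatically by Silvestrov \cite{Si97}. Sodin \cite{So10} proved, for unimodular entries, that a limiting edge profile exists, and Liu and Zou \cite{LZ24} treated more general profiles and dimensions. In these works the limit is characterised by an infinite sum over diagrams. To our knowledge it has not been evaluated.

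At the opposite extreme there are tridiagonal models that can be solved exactly. The Gaussian $\alpha$-ensemble has i.i.d.\ standard normal diagonal entries, and i.i.d.\ off-diagonal entries whose squares have the gamma distribution $\Gamma[\alpha,1]$. Its mean spectral measure $\rho_\alpha$ at the boundary equals the limiting density of the Gaussian $\beta$-ensemble with $\beta=2\alpha/N$ \cite{ABG12,DS15}; see \cite{NTT26} for the law of the spectral measure itself. Its density of states is $\partial_\alpha(\alpha\rho_\alpha)$ \cite{Ma20}. Forrester and Mazzuca \cite{FM21} obtained $\rho_\alpha$ from a Riccati equation supplied by the loop equations, and showed that Dyson's disordered chain \cite{Dy53} belongs to the same family.

Our starting point is that this solvability extends to any number of channels. Fix $\beta\in\{1,2\}$, $W\ge1$ and $\alpha>W-1$, and put $\kappa=\beta/2$. Let $V$ and $X>0$ be $W\times W$ matrices, real symmetric for $\beta=1$ and complex Hermitian for $\beta=2$, with densities proportional to
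\begin{equation}\label{VX}
e^{-\kappa\Tr V^2/2},\qquad (\det X)^{\kappa(\alpha-W+1)-1}e^{-\kappa\Tr X}.
\end{equation}
Set $B=UX^{1/2}$, with $U$ an independent Haar orthogonal or unitary matrix. The \emph{block $\alpha$-ensemble} is
\begin{equation}\label{HN}
H_N=\begin{bmatrix}V_1&B_1\\ B_1^*&V_2&\ddots\\ &\ddots&\ddots&B_{N-1}\\ &&B_{N-1}^*&V_N\end{bmatrix},
\end{equation}
where all $V_j,B_j$ are independent copies of $V,B$. The case $W=1$, $\beta=2$ is unitarily equivalent to the Gaussian $\alpha$-ensemble. For $\alpha=W$ the entries of $B$ are i.i.d.\ standard Gaussians, and (\ref{HN}) is the one-dimensional Wegner orbital model \cite{We79}.

Let $\mu_\alpha$ denote the density of states of (\ref{HN}). Let $\rho_\alpha$ denote the $N\to\infty$ limit of the probability measure with Stieltjes transform $W^{-1}\E\Tr[(z-H_N)^{-1}]_{11}$, where the subscript refers to the first block. For $\Im z>0$ define
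\begin{equation}\label{tau}
\tau_\alpha(z)=\E\det(z-V)^{-\kappa\alpha}
=C_\alpha\int_{(0,\infty)^W}\prod_{l=1}^Wt_l^{\kappa(\alpha-W+1)-1}e^{\kappa(izt_l-t_l^2/2)}\prod_{j<k}|t_k-t_j|^\beta\,dt .
\end{equation}
Here $C_\alpha\neq0$ is independent of $z$, and the second form shows that $\tau_\alpha$ is entire.

\begin{theorem}\label{T1}
The limits $\rho_\alpha$ and $\mu_\alpha$ exist, and $\tau_\alpha$ has no zeros in $\Im z\ge0$. For $\Im z>0$,
\begin{equation}\label{main1}
\int\frac{\rho_\alpha(d\lambda)}{z-\lambda}=-\frac1{\kappa\alpha W}\frac{\tau_\alpha'(z)}{\tau_\alpha(z)},\qquad
\int\log(z-\lambda)\,\mu_\alpha(d\lambda)=-\frac1{\kappa W}\frac{\partial}{\partial\alpha}\log\tau_\alpha(z).
\end{equation}
Consequently both measures have real analytic densities, given by
\begin{equation}\label{dens}
\rho_\alpha(\lambda)=\frac1{\pi\kappa\alpha W}\Im\frac{\tau_\alpha'(\lambda)}{\tau_\alpha(\lambda)},\qquad
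\mu_\alpha(\lambda)=\frac{\partial}{\partial\alpha}\big(\alpha\rho_\alpha(\lambda)\big).
\end{equation}
\end{theorem}

In the complex case, the Riccati equation of \cite{FM21} is replaced by a form of the fourth Painlev\'e equation.

\begin{proposition}\label{P2}
Let $\beta=2$. The function $S=-\tau_\alpha'/\tau_\alpha$ satisfies
\begin{equation}\label{PIV}
S'''-6(S')^2+\big(4(\alpha+W)-z^2\big)S'+zS-2\alpha W=0 .
\end{equation}
The $2n$-th moments of $\rho_\alpha$ and $\mu_\alpha$ are $M_n/(\alpha W)$ and $W^{-1}\partial_\alpha M_n$ respectively, where $M_{-1}=0$, $M_0=\alpha W$, and for $n\ge1$
\begin{multline}\label{rec}
(n+1)M_n=(4n-2)(\alpha+W)M_{n-1}+(2n-1)(n-1)(2n-3)M_{n-2}\\
+3\sum_{k=1}^{n-1}(2k-1)(2n-2k-1)M_{k-1}M_{n-k-1}.
\end{multline}
\end{proposition}

Our main result concerns the edge as $W\to\infty$. It applies to two families of matrices, each with an effective width $D$:
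\begin{itemize}
\item[(a)] the band matrices (\ref{cov}), with $D^2=\sum_xx^2s(x)$;
\item[(b)] the Wegner model $H_N/\sqrt{3W}$ with $\beta=2$ and $\alpha=W$, with $D^2=2W^2/3$.
\end{itemize}

\begin{theorem}\label{T3}
The Painlev\'e I equation
\begin{equation}\label{PI}
w''(\zeta)=18\big(w(\zeta)^2-\zeta\big)
\end{equation}
has exactly one solution that is holomorphic with $\Im w\ge0$ in the upper half plane. It has no real poles, and it is the tritronqu\'ee solution with $w\sim\sqrt\zeta$ for $-2\pi/5<\arg\zeta<6\pi/5$. In both cases {\rm (a)} and {\rm (b)}, the density of states satisfies, for every real $y$,
\begin{equation}\label{edge}
\lim_{W\to\infty}D^{6/5}\,\mu\big([2+yD^{-4/5},\infty)\big)=\frac1\pi\int_y^\infty\Im w(y')\,dy' .
\end{equation}
\end{theorem}

Thus $\pi^{-1}\Im w$ plays the same role for one-dimensional band matrices as the Airy profile does for full matrices. Its two tails are given in Remark \ref{R5}.

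Several ingredients have a history. Explicit stationary laws for random continued fractions go back to \cite{Dy53}. Complex versions appear in \cite{MTW08}, and matrix versions in \cite{Be95,GT16,GBL21}. That moments of the Gaussian unitary characteristic polynomial are Painlev\'e IV $\tau$-functions is known \cite{FW01}, and (\ref{rec}) is the recurrence of Carrell and Chapuy \cite{CC15} for rooted maps. Painlev\'e I is known to govern the asymptotic enumeration of maps \cite{DGZ95,BGR08}, which are in turn related to labelled one-face maps \cite{CMS09}. What is new here, as far as we know, is the exact solution of (\ref{HN}) and the resulting evaluation of the band matrix edge.

Section \ref{S2} collects the required background. Theorem \ref{T1} is proved in Section \ref{S3}, together with its analogue for Dyson's chain. Proposition \ref{P2} is derived from loop equations in Section \ref{S4}, and Theorem \ref{T3} is proved in Section \ref{S5}.

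\section{Preliminaries}\label{S2}

\subsection{The matrix Riccati recursion}

Let $\mathcal S$ be the real vector space of $W\times W$ real symmetric ($\beta=1$) or Hermitian ($\beta=2$) matrices. Let $\Omega\subset\mathcal S$ be the cone of positive definite matrices, and let $\mathcal T=\mathcal S+i\Omega$. On $\mathcal T$, powers of $\det x$ are defined through the holomorphic branch of $\log\det x$ with $\log\det(i\mathbb I)=i\pi W/2$. The map $x\mapsto-x^{-1}$ preserves $\mathcal T$, and $\Im x\ge\eta$ implies $\|x^{-1}\|\le1/\eta$.

Fix $z$ with $\eta=\Im z>0$. Taking Schur complements in (\ref{HN}) from the last block upwards gives
\begin{equation}\label{ric}
x_N=z-V_N,\qquad x_j=z-V_j-B_jx_{j+1}^{-1}B_j^* .
\end{equation}
We have $\Im x_j\ge\eta$ for all $j$, and
\begin{equation}\label{schur}
[(z-H_N)^{-1}]_{11}=x_1^{-1},\qquad \Tr\log(z-H_N)=\sum_{j=1}^N\log\det x_j .
\end{equation}

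We use the Wishart integral \cite[Ch.~VII]{FK94}: for $M\in\Omega+i\mathcal S$,
\begin{equation}\label{wish}
\int_\Omega(\det X)^{\kappa(\alpha-W+1)-1}e^{-\kappa\Tr MX}dX={\rm const}\cdot(\det M)^{-\kappa\alpha}.
\end{equation}
Taking $M=-i(z-V)$ and averaging over $V$ gives the second equality in (\ref{tau}). A further consequence is the following.

\begin{lemma}\label{L21}
For $K\in\Omega$ and $M\in\Omega+i\mathcal S$,
\begin{equation}\label{BMB}
\E\,e^{-\kappa\Tr KBMB^*}=\E_U\det(\mathbb I+U^*KUM)^{-\kappa\alpha}.
\end{equation}
\end{lemma}

\begin{proof}
Both sides are holomorphic in $M$, so we may assume $M\in\Omega$. The matrices $X^{1/2}MX^{1/2}$ and $M^{1/2}XM^{1/2}$ have the same eigenvalues. Since $U$ is Haar distributed, $BMB^*$ therefore has the law of $UM^{1/2}XM^{1/2}U^*$. Now average over $X$ using (\ref{wish}).
\end{proof}

\subsection{Moments of band matrices and one-face maps}

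Case (b) also has a covariance of the form (\ref{cov}). Its index set is the group $\Z\times\Z/W\Z$, and $s(x)=1/(3W)$ when the first coordinate $x_1$ lies in $\{-1,0,1\}$, while $s(x)=0$ otherwise. Write $\hat x=x$ in case (a) and $\hat x=Wx_1$ in case (b). Then $D^2$ is the variance of $\hat x$ under $s$ in both cases. With $\varphi$ the standard normal density, the convolution powers of $s$ satisfy
\begin{align}
\sup_x s^{*\ell}(x)&\le \frac{C}{D\sqrt\ell}\qquad(\ell\ge1),\label{llt1}\\
\sup_x\Big|D\sqrt\ell\,s^{*\ell}(x)-\varphi\Big(\frac{\hat x}{D\sqrt\ell}\Big)\Big|&\to0\qquad(\ell,W\to\infty).\label{llt2}
\end{align}
Here and below $C$ may change from line to line and may depend on $f$.

In case (b) these are the local limit theorem for uniform steps on $\{-1,0,1\}$. In case (a), $s\le C/W$ everywhere, and $s\ge c/W$ on at least $cW$ consecutive integers. Hence its Fourier transform satisfies
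\[
|\tilde s(\theta)|\le1-c\min(1,W^2\theta^2)\quad(|\theta|\le\pi),\qquad \int_{-\pi}^\pi|\tilde s|^2\le C/W .
\]
In the inversion integral for $s^{*\ell}$ with $\ell\ge2$, the range $|\theta|\ge1/W$ thus contributes $O(e^{-c\ell}/W)$. The remaining range gives (\ref{llt1}) and (\ref{llt2}), because $\tilde s(\theta/D)=1-\theta^2/2+O(\theta^4)$.

The measure $\mu$ is symmetric, and its even moments are $m_{2n}=\E(H^{2n})_{00}$. In Wick's formula, a pairing glues the sides of a $2n$-gon into a rooted orientable map $\mathfrak m$ with one face and $n$ edges. A map of genus $g$ has $n+1-2g$ vertices. Therefore
\begin{equation}\label{wick}
m_{2n}=\sum_{0\le g\le n/2}m_{2n,g},\qquad
m_{2n,g}=\sum_{\mathfrak m\text{ of genus }g}\ \sum_{x}\ \prod_{\{u,v\}\text{ edge of }\mathfrak m}s(x_u-x_v).
\end{equation}
The inner sum is over labellings of the vertices by the index set, with one vertex labelled $0$. In particular $m_{2n,0}$ is the Catalan number ${\rm Cat}_n$.

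The number of rooted one-face maps of genus $g$ with $k$ edges is \cite{HZ86}
\begin{equation}\label{HZ}
{\rm Cat}_k\,\frac{k!}{(k-2g)!}\,[\xi^{2g}]\Big(\frac{\xi/2}{\tanh(\xi/2)}\Big)^{k+1}\le4^k\,k^{2g}\,2^{k+1}.
\end{equation}
The inequality is Cauchy's estimate on $|\xi|=1$.

\section{Solving the Riccati recursion with $W$ channels}\label{S3}

\subsection{The block $\alpha$-ensemble}

We do not determine the stationary law of (\ref{ric}). Instead we exhibit a \emph{complex} measure that is stationary when tested against holomorphic functions, which is all that (\ref{schur}) requires. Define $\nu$ and $P$ by
\begin{equation}\label{nu}
\int F\,d\nu=\E\big[F(z-V)\det(z-V)^{-\kappa\alpha}\big],\qquad (PF)(x)=\E\,F(z-V-Bx^{-1}B^*).
\end{equation}
The measure $\nu$ has finite total variation and total mass $\tau_\alpha(z)$. Let $\mathcal A$ be the space of bounded holomorphic functions on $\{x\in\mathcal T:\Im x>\eta/2\}$. The operator $P$ maps $\mathcal A$ into itself.

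\begin{lemma}\label{L31}
For all $F\in\mathcal A$ we have $\int PF\,d\nu=\int F\,d\nu$.
\end{lemma}

\begin{proof}
First take $F_K(x)=e^{i\kappa\Tr Kx}$ with $K\in\Omega$. Complete the square in the Gaussian weight and shift the contour $V\mapsto V-iK$. During the shift $z-V$ stays in $\mathcal T$. This gives
\begin{equation}\label{a1}
\int F_K\,d\nu=e^{i\kappa z\Tr K-\kappa\Tr K^2/2}\;\E\det(z+iK-V)^{-\kappa\alpha}.
\end{equation}
On the other hand, Lemma \ref{L21} with $M=ix^{-1}$ gives
\[
(PF_K)(x)=e^{i\kappa z\Tr K-\kappa\Tr K^2/2}\,(\det x)^{\kappa\alpha}\,\E_U\det(x+iU^*KU)^{-\kappa\alpha}.
\]
The factor $(\det x)^{\kappa\alpha}$ cancels the weight in (\ref{nu}). The conjugation by $U$ is absorbed by the invariance of $V$. So $\int PF_K\,d\nu$ also equals (\ref{a1}).

For general $F\in\mathcal A$ put $F^{\delta}(x)=F(x)\det(\mathbb I-i\delta x)^{-m}$ with $\delta>0$. For $m$ large, $F^\delta$ belongs to the Hardy space $H^2$ of the tube $\Im x>\eta/2$. By the Paley--Wiener theorem for tubes over cones \cite[Ch.~III]{SW71},
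\[
F^\delta(x)=\int_\Omega F_K(x-i\eta/2)\,\phi(K)\,dK\qquad\text{for some }\phi\in L^2(\Omega).
\]
On $\Im x\ge\eta$ the integrand is bounded by the integrable function $|\phi(K)|e^{-\kappa\eta\Tr K/2}$. Fubini's theorem then proves the claim for $F^\delta$. Since $|F^\delta|\le|F|$, we may let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Suppose first that $\eta\ge1$ and $q:=\E\|B\|^2/\eta^2<1$. We also restrict $z$ to an open set on which $\tau_\alpha\ne0$. This is possible because $z^{\kappa\alpha W}\tau_\alpha(z)\to1$ as $z\to i\infty$.

The quantity $(P^NF)(x)$ is the mean of $F(x_1')$, where $x_j'$ obeys the recursion in (\ref{ric}) for $j\le N$, started from $x'_{N+1}=x$. For $\Im x\ge\eta$ we have
\[
\|x_N-x_N'\|\le\frac{\|B_N\|^2}{\eta},\qquad \|x_j-x_j'\|\le\frac{\|B_j\|^2}{\eta^2}\|x_{j+1}-x_{j+1}'\| .
\]
Hence $\E\|x_1-x_1'\|\le\eta q^N$. Applying Lemma \ref{L31} $N$ times, we obtain
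\begin{equation}\label{a2}
\Big|\int F\,d\nu-\tau_\alpha(z)\,\E F(x_1)\Big|\le C(z)\,{\rm Lip}(F)\,q^N ,
\end{equation}
where ${\rm Lip}(F)$ is the Lipschitz constant on $\Im x\ge\eta$.

We apply (\ref{a2}) twice. First take $F=\Tr x^{-1}$, for which $\int F\,d\nu=-\tau_\alpha'/(\kappa\alpha)$. Next take $F=(1-(\det x)^{-t})/t$ with $0<t\le1$. These functions have uniformly bounded Lipschitz constants and are dominated by $|\log\det x|$ on $\Im x\ge\eta$. Letting $t\to0$ extends (\ref{a2}) to $F=\log\det x$, for which $\int F\,d\nu=-\kappa^{-1}\partial_\alpha\tau_\alpha$.

In (\ref{schur}), $x_j$ has the law of $x_1$ for a matrix with $N-j+1$ blocks. It follows that, for our $z$, the transforms in (\ref{main1}) of the two finite-$N$ measures converge to the stated right-hand sides. These measures have all moments bounded uniformly in $N$. So they converge, and their limits satisfy (\ref{main1}) on an open set of $z$.

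Write $G$ for the Stieltjes transform of $\rho_\alpha$. The identity $\tau_\alpha'=-\kappa\alpha WG\tau_\alpha$ continues analytically to $\Im z>0$. A non-zero solution of this linear equation cannot vanish there, so both formulas in (\ref{main1}) hold throughout the half plane. A real zero of $\tau_\alpha$ would give $G$ a pole with negative residue, which is impossible for a positive measure. Finally, Stieltjes inversion gives (\ref{dens}).
\end{proof}

\subsection{Dyson's chain}

Let $A_N$ be the block tridiagonal matrix with zero diagonal blocks, with $B_j$ above the diagonal and $-B_j^*$ below. For $W=1$ this is Dyson's type I chain with gamma distributed disorder. Let $\mu^{\text{a-s}}$ be the density of states of $iA_N$.

\begin{proposition}
For $\omega>0$, and with $Y=\omega+X/\omega$,
\begin{equation}\label{dy}
\frac W2\int\log(\omega^2+\lambda^2)\,\mu^{\text{\rm a-s}}(d\lambda)=\frac{\E[(\det Y)^{-\kappa\alpha}\log\det Y]}{\E[(\det Y)^{-\kappa\alpha}]}.
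\end{equation}
\end{proposition}

\begin{proof}
Now $\det(\omega+A_N)=\prod_j\det x_j$, with $x_j=\omega+B_jx_{j+1}^{-1}B_j^*$. Give $x$ the law of $Y$ reweighted by $(\det Y)^{-\kappa\alpha}$, and let $X'$ be an independent copy of $X$. By (\ref{wish}) and (\ref{BMB}), the Laplace transforms of $x-\omega$ and of $Bx^{-1}B^*$ are the same constant multiple of
\[
\E\,e^{-\kappa\Tr(KX/\omega+XX'/\omega^2)}\qquad\text{and}\qquad \E\,e^{-\kappa\Tr(KX'/\omega+XX'/\omega^2)}
\]
respectively. These are equal, so this law is stationary. For large $\omega$, the contraction estimate used for (\ref{a2}) gives (\ref{dy}). Both sides are analytic in $\omega>0$.
\end{proof}

\section{Solving the loop equations --- Painlev\'e IV and the moments}\label{S4}

From now on $\beta=2$. We derive (\ref{PIV}) by the method of Adler and van Moerbeke \cite{AvM01}.

\begin{proof}[Proof of Proposition \ref{P2}]
Define
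\[
\mathcal F=\log\int_{(0,\infty)^W}\prod_{l=1}^Wt_l^{\alpha-W}e^{-t_l^2/2+u_1t_l+u_2t_l^2+u_3t_l^3}\prod_{j<k}(t_k-t_j)^2\,dt ,
\]
regarded as a formal series in $u_2,u_3$. Subscripts denote derivatives in the $u_k$. Every integral of this unitary type satisfies the KP equation \cite{AvM01}
\begin{equation}\label{KP}
\mathcal F_{1111}+6\mathcal F_{11}^2+3\mathcal F_{22}-4\mathcal F_{13}=0 .
\end{equation}
Integrating by parts against $\sum_l\partial_{t_l}t_l$ and $\sum_l\partial_{t_l}t_l^2$ gives the first two loop equations. At $u_3=0$ they read
\[
(1-2u_2)\mathcal F_2=u_1\mathcal F_1+\alpha W,\qquad (1-2u_2)\mathcal F_3=u_1\mathcal F_2+(\alpha+W)\mathcal F_1 .
\]
Hence at $u_2=u_3=0$, writing $u=u_1$,
\[
\mathcal F_{22}=u^2\mathcal F_{11}+3u\mathcal F_1+2\alpha W,\qquad
\mathcal F_{13}=(u^2+\alpha+W)\mathcal F_{11}+2u\mathcal F_1+\alpha W .
\]
Substituting in (\ref{KP}) gives
\[
\mathcal F_{1111}+6\mathcal F_{11}^2-\big(u^2+4(\alpha+W)\big)\mathcal F_{11}+u\mathcal F_1+2\alpha W=0 .
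\]
Continuing to $u=iz$, where $\mathcal F_1=iS$, this is (\ref{PIV}).

The measure $\rho_\alpha$ is symmetric. By (\ref{main1}), $S\sim\sum_nM_nz^{-2n-1}$ as $z\to i\infty$, where $M_n/(\alpha W)$ is the $2n$-th moment of $\rho_\alpha$. Equating coefficients in (\ref{PIV}) gives (\ref{rec}). The expansion of $\E\det(\mathbb I-V/z)^{-\alpha}$ in powers of $1/z$ is locally uniform in complex $\alpha$, so it may be differentiated in $\alpha$. The second formula in (\ref{main1}) then gives the moments of $\mu_\alpha$.
\end{proof}

By (\ref{rec}), $M_n$ is a symmetric polynomial in $\alpha$ and $W$, with homogeneous parts of degrees $n+2-2g$ for $0\le g\le n/2$. Write $M_n|_{\alpha=W}=\sum_gQ_g(n)W^{n+2-2g}$. By symmetry, $\partial_\alpha M_n$ at $\alpha=W$ is half the derivative of this expression with respect to $W$.

In case (b), the term $m_{2n,g}$ in (\ref{wick}) is $W^{-2g}$ times a number independent of $W$. Comparing powers of $W$ therefore gives
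\begin{equation}\label{MS}
m_{2n,g}=\tfrac12(n+2-2g)\,Q_g(n)\,3^{-n}W^{-2g}.
\end{equation}
Let $\rho$ denote the boundary measure in the normalisation of case (b), and let $r_{2n}$ be its moments. Then
\begin{equation}\label{rn}
r_{2n}=\sum_gQ_g(n)\,3^{-n}W^{-2g}=\sum_g\frac{2\,m_{2n,g}}{n+2-2g}.
\end{equation}

\begin{remark}
1. The first two polynomials are $M_1=\alpha W(\alpha+W)$ and $M_2=\alpha W(2\alpha^2+5\alpha W+2W^2+1)$. At $W=1$ they give the moments $1+\alpha$ and $3+5\alpha+2\alpha^2$ listed in \cite{FM21}.

2. According to \cite{CC15}, $Q_g(n)$ is the number of rooted maps of genus $g$ with $n$ edges. So (\ref{MS}) is the counting identity behind the Marcus--Schaeffer bijection with labelled one-face maps \cite{CMS09}. That bijection suggested the link with Painlev\'e I, although the proofs here do not use it.
\end{remark}

\section{Application to the spectral edge of random band matrices}\label{S5}

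Put $\epsilon=D^{-4/5}$. The proof of Theorem \ref{T3} has two parts. We first show that the edge profile exists and is the same in cases (a) and (b). We then compute it in case (b).

\subsection{The edge profile does not depend on the model}

The reduction to diagrams in the next lemma follows the approach of \cite{CMS09,So10}.

\begin{lemma}\label{L51}
For all $n,g\ge1$,
\begin{equation}\label{dom}
m_{2n,g}\le4^nn^{-3/2}\Big(\frac{C(n\epsilon)^{5/2}}{\sqrt g}\Big)^g .
\end{equation}
For fixed $g\ge0$ and $n,W\to\infty$,
\begin{equation}\label{fixg}
m_{2n,g}\sim c_g\,4^nn^{-3/2}(n\epsilon)^{5g/2}.
\end{equation}
The constants $c_g>0$ are the same in cases {\rm (a)} and {\rm (b)} and do not depend on $f$. Moreover $c_0=\pi^{-1/2}$.
\end{lemma}

\begin{proof}
The case $g=0$ is Stirling's formula. Let $g\ge1$. From a map in (\ref{wick}), repeatedly delete leaves, and then suppress the vertices of degree two. What remains is a \emph{scheme} $\mathfrak s$, meaning a one-face map of genus $g$ with all degrees at least three. Its number of edges $k$ satisfies $2g\le k\le6g-3$. Edge $i$ of the scheme stands for a path of length $\ell_i\ge1$, and we put $L=\sum_i\ell_i$.

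Since $s$ has total mass one, the sum over labellings in (\ref{wick}) equals
\[
p(\mathfrak s,\ell)=\sum_x\prod_{i=1}^ks^{*\ell_i}(x_{u_i}-x_{v_i}),
\]
where now only the vertices of $\mathfrak s$ are labelled, one of them by $0$.

To rebuild the map, attach a plane tree to each of the $2L$ corners along the paths. With $n$ edges in total, this can be done in $\frac Ln\binom{2n}{n-L}$ ways. The map has $2n$ possible roots and the scheme has $2k$. Hence
\begin{equation}\label{scheme}
m_{2n,g}=\sum_{\text{rooted }\mathfrak s}\frac1k\sum_{\ell_1,\dots,\ell_k\ge1}L\binom{2n}{n-L}p(\mathfrak s,\ell).
\end{equation}

Fix a spanning tree $T$ of $\mathfrak s$. Exactly $2g$ edges lie outside $T$. Give the edges of $T$ independent label increments with laws $s^{*\ell_i}$. Then
\begin{equation}\label{ptree}
p(\mathfrak s,\ell)=\E\prod_{i\notin T}s^{*\ell_i}(x_{u_i}-x_{v_i})\le C^gD^{-2g}\prod_{i\notin T}\ell_i^{-1/2},
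\end{equation}
by (\ref{llt1}). Put $r=k-g$, so that $g\le r\le5g-3$. Since $\ell^{-1/2}\le2[\xi^{\ell-1}](1-\xi)^{-1/2}$,
\[
\sum_{\ell_1+\dots+\ell_k=L}\ \prod_{i\notin T}\ell_i^{-1/2}\le4^g[\xi^{L-k}](1-\xi)^{-r}\le\frac{4^gL^{r-1}}{(r-1)!}.
\]
We also have $\binom{2n}{n-L}\le C4^nn^{-1/2}e^{-L^2/2n}$, and so $\sum_LL^r\binom{2n}{n-L}\le4^n(Cnr)^{r/2}$. One scheme thus contributes to (\ref{scheme}) at most
\begin{equation}\label{one}
4^nC^gD^{-2g}(n/g)^{r/2}.
\end{equation}
By (\ref{HZ}) there are at most $C^gg^{2g}$ rooted schemes of genus $g$. We may assume $n\ge2g$, so (\ref{one}) is largest when $r=5g-3$. Since $D^{-2}=\epsilon^{5/2}$, this proves (\ref{dom}).

Now fix $g$. By (\ref{one}), the schemes with $k<6g-3$ are negligible in (\ref{fixg}). For the others, let $\ell_i/\sqrt n\to y_i>0$. The increments $\hat x/(Dn^{1/4})$ along $T$ converge to independent centred Gaussians with variances $y_i$. By (\ref{llt2}) and (\ref{ptree}),
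\[
D^{2g}n^{g/2}p(\mathfrak s,\ell)\to\psi_{\mathfrak s}(y)>0,
\]
where $\psi_{\mathfrak s}$ is a Gaussian integral that involves only $\mathfrak s$ and $y$. Also $4^{-n}\sqrt{\pi n}\binom{2n}{n-L}\to e^{-|y|^2}$, where $|y|=\sum_iy_i$. The bounds above supply the integrable majorant $C(1+|y|)e^{-|y|^2/2}\prod_{i\notin T}y_i^{-1/2}$ for the resulting Riemann sums. So (\ref{fixg}) holds with
\[
c_g=\frac1{(6g-3)\sqrt\pi}\sum_{\mathfrak s:\,k=6g-3}\ \int_{(0,\infty)^{6g-3}}|y|\,e^{-|y|^2}\psi_{\mathfrak s}(y)\,dy .\qedhere
\]
\end{proof}

Define
\begin{equation}\label{Phi}
\Phi(t)=\sum_{g\ge0}c_g\,t^{(5g-3)/2},\qquad t>0 .
\end{equation}
The series converges by (\ref{dom}). Let $\sigma_W$ be the image of $\epsilon^{-3/2}\mu$ under $\lambda\mapsto y=(\lambda-2)/\epsilon$. In case (b), let $\tilde\sigma_W$ be the image of $\epsilon^{-5/2}\rho$ under the same map.

\begin{lemma}\label{L52}
The measures $\sigma_W$ converge vaguely, and are tight at $+\infty$. Their limit $\sigma$ is characterised by
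\begin{equation}\label{lap}
\int e^{ty}\sigma(dy)=\tfrac12\Phi(t),\qquad t>0 .
\end{equation}
In case {\rm (b)}, moreover, locally uniformly for $\Im\zeta>0$,
\begin{equation}\label{h}
\int\frac{\tilde\sigma_W(dy)}{(\zeta-y)^3}\to h(\zeta):=\int\frac{\sigma(dy)}{(\zeta-y)^2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $n\epsilon\to t>0$. Lemma \ref{L51} and dominated convergence give $\epsilon^{-3/2}4^{-n}m_{2n}\to\Phi(t)$. By symmetry, half of $m_{2n}$ comes from $\lambda>0$. There $(\lambda/2)^{2n}=e^{n\epsilon\bar y}$ with $\bar y=(2/\epsilon)\log(\lambda/2)$.

Weight the law of $\bar y$ by $e^{n_1\epsilon\bar y}$, where $n_1\epsilon\to1$. The resulting finite measures have moment generating functions that converge in a neighbourhood of the origin, so they converge weakly. Since $\bar y-y\to0$ locally uniformly, the first assertion follows. From (\ref{lap}) with $t=1/R$ we also get
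\begin{equation}\label{grow}
\sigma([-R,\infty))\le CR^{3/2},\qquad R\ge1 .
\end{equation}

For $g\le n/2$ we have $(n+2)/(n+2-2g)\le g+1$. So (\ref{rn}) and Lemma \ref{L51} give
\[
\epsilon^{-5/2}4^{-n}r_{2n}\to2\Phi(t)/t,\qquad\text{and}\qquad r_{2n}\le C4^nn^{-5/2}\quad(1\le n\le1/\epsilon).
\]
By the preceding argument, $\tilde\sigma_W$ converges to the measure with Laplace transform $\Phi(t)/t$. This measure is $2\sigma([y,\infty))\,dy$.

Markov's inequality with $n=\lfloor1/(R\epsilon)\rfloor$ gives $\tilde\sigma_W([-R,\infty))\le CR^{5/2}$ for $1\le R\le1/\epsilon$. For larger $R$ the same bound holds because the total mass is $\epsilon^{-5/2}$. As $5/2<3$, we may pass to the limit in the integral in (\ref{h}). An integration by parts identifies the limit as $h$.
\end{proof}

\subsection{The edge profile and Painlev\'e I}

\begin{lemma}\label{L53}
There is a solution $w$ of (\ref{PI}) in the upper half plane such that, for some real constant $c$,
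\begin{equation}\label{herg}
w(\zeta)=c+\int\Big(\frac1{y-\zeta}-\frac y{1+y^2}\Big)\sigma(dy).
\end{equation}
\end{lemma}

\begin{proof}
We work in case (b), and let $G$ be the Stieltjes transform of $\rho$. Then $S(\sqrt{3W}\lambda)=W^2G(\lambda)/\sqrt{3W}$. Using $W^{-2}=\frac23\epsilon^{5/2}$, equation (\ref{PIV}) becomes
\[
\tfrac29\epsilon^{5/2}G'''-2(G')^2+(8-3\lambda^2)G'+3\lambda G-6=0 .
\]
Differentiating twice and writing $p=G'$, we obtain
\begin{equation}\label{p4}
\tfrac29\epsilon^{5/2}p''''-4(p')^2+(8-3\lambda^2-4p)p''-9\lambda p'=0 .
\end{equation}
Define $w_W$ by $p(2+\epsilon\zeta)=-1+2\sqrt\epsilon\,w_W(\zeta)$. Then (\ref{p4}) reads
\begin{equation}\label{w4}
w_W''''-36(w_W')^2-36\,w_Ww_W''=\sqrt\epsilon\,\Big[\big(54\zeta+\tfrac{27}2\epsilon\zeta^2\big)w_W''+\tfrac{81}2(2+\epsilon\zeta)w_W'\Big].
\end{equation}
The derivative $w_W'$ is exactly the left-hand side of (\ref{h}). So $w_W'\to h$ locally uniformly, together with all its derivatives.

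We next find the behaviour of $h$ on the line $\zeta=\xi+i$ as $\xi\to+\infty$. Integrate the identity
\[
\frac1{(\zeta-y)^2}=\int_0^1te^{-t(\zeta-y)}dt+e^{y-\zeta}\Big(\frac1{\zeta-y}+\frac1{(\zeta-y)^2}\Big)
\]
against $\sigma$. By (\ref{lap}), and since $\Phi(t)=\pi^{-1/2}t^{-3/2}+O(t)$ as $t\to0$,
\begin{equation}\label{has}
h(\zeta)=\tfrac12\int_0^1te^{-t\zeta}\Phi(t)\,dt+O(e^{-\xi})=\tfrac12\zeta^{-1/2}+O(\xi^{-3}).
\end{equation}
On the same line $h'\to0$, by (\ref{grow}) and dominated convergence.

In particular $h$ is not constant. At a point where $h'\ne0$, equation (\ref{w4}) shows that $w_W$ converges. Hence $w_W\to w$ locally uniformly, where $w'=h$. In the limit (\ref{w4}) becomes $(w''-18w^2)''=0$, so that
\[
w''-18w^2=a\zeta+b
\]
for some constants $a,b$. By (\ref{has}), $w=d+\sqrt\zeta+O(\xi^{-2})$ on the line, for some constant $d$. Thus
\[
a\zeta+b=-18\big(\zeta+2d\sqrt\zeta+d^2\big)+o(1).
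\]
This forces $d=0$, $a=-18$ and $b=0$, which is (\ref{PI}).

The integral in (\ref{herg}) converges by (\ref{grow}), and its derivative is $h$. So (\ref{herg}) holds with a complex constant $c$. As $\xi\to+\infty$ on the line, the imaginary parts of $w$ and of the integral both tend to zero. Hence $c$ is real.
\end{proof}

\begin{lemma}\label{L54}
At most one solution of (\ref{PI}) satisfies $w=\sqrt\zeta+O(|\zeta|^{-3/2})$ as $\zeta\to\infty$ along the ray $\arg\zeta=2\pi/5$. Every solution that is holomorphic with $\Im w\ge0$ in the upper half plane has this behaviour.
\end{lemma}

\begin{proof}
The difference $v$ of two such solutions $w_1,w_2$ satisfies $v''=18(w_1+w_2)v$. In the variable $r=|\zeta|$ on the ray, this reads
\[
\frac{d^2v}{dr^2}=\big(-36\sqrt r+O(r^{-3/2})\big)v .
\]
By the Liouville--Green theorem \cite[Ch.~6]{Ol74}, every non-zero solution has the form
\[
r^{-1/8}\Big(A_+e^{24ir^{5/4}/5}+A_-e^{-24ir^{5/4}/5}+o(1)\Big),\qquad(A_+,A_-)\ne(0,0).
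\]
This is incompatible with $v=O(r^{-3/2})$, so $v=0$.

If $\Im w\ge0$ in the half plane, the Herglotz representation gives $w=O(|\zeta|)$ in a sector around the ray. Cauchy's estimate then gives $w''=O(1/|\zeta|)$. By (\ref{PI}), $w=\pm\sqrt\zeta+O(|\zeta|^{-3/2})$, and the condition $\Im w\ge0$ selects the plus sign.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Existence follows from Lemma \ref{L53}, since (\ref{herg}) has positive imaginary part. Uniqueness follows from Lemma \ref{L54}. Boutroux's tritronqu\'ee solution for the sector $-2\pi/5<\arg\zeta<6\pi/5$ satisfies $w=\sqrt\zeta+O(|\zeta|^{-2})$ in closed subsectors \cite{JK01}. By Lemma \ref{L54} it coincides with our solution.

Every solution of (\ref{PI}) is meromorphic in the plane, with only double poles. On the other hand (\ref{herg}) gives $w(y+i\delta)=O(1/\delta)$ as $\delta\to0^+$. So $w$ has no real poles, and Stieltjes inversion gives $\sigma(dy)=\pi^{-1}\Im w(y)\,dy$.

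By Lemmas \ref{L51} and \ref{L52}, the measure $\sigma$ is the limit of $\sigma_W$ in case (a) as well as in case (b). It has no atoms, and the $\sigma_W$ are tight at $+\infty$. Therefore $\sigma_W([y,\infty))\to\sigma([y,\infty))$, which is (\ref{edge}).
\end{proof}

\begin{remark}\label{R5}
1. The substitution $w(\zeta)=\frac13b^2u(-b\zeta)$, with $b=54^{1/5}$, turns (\ref{PI}) into the standard form $u''=6u^2+x$. The functions $w(\zeta)$ and $\overline{w(\bar\zeta)}$ are adjacent tritronqu\'ee solutions, and Kapaev \cite{Ka04} computed the exponentially small difference between such solutions. In our normalisation this gives the second of the two tails
\[
\frac1\pi\Im w(y)\sim\frac{\sqrt{|y|}}\pi\quad(y\to-\infty),\qquad
\frac1\pi\Im w(y)\sim\frac{y^{-1/8}}{4\pi^{3/2}}\exp\Big(-\frac{24}5y^{5/4}\Big)\quad(y\to+\infty).
\]
The first tail follows from $w\sim\sqrt\zeta$ and matches the semi-circle law.

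2. The diagram sums $c_g$ are now explicit. Substituting $w\sim\sum_gw_g\zeta^{(1-5g)/2}$ in (\ref{PI}) gives
\[
w_0=1,\qquad w_{g+1}=\frac{25g^2-1}{144}\,w_g-\frac12\sum_{j=1}^gw_jw_{g+1-j}.
\]
Watson's lemma applied to (\ref{has}) shows that $c_g=-2w_g/\Gamma((5g-1)/2)$. For example, $c_1=1/72$.

3. Theorem \ref{T3} is proved for complex Gaussian entries, with the limit $N\to\infty$ taken first. We have not treated other entry distributions. For real symmetric matrices Theorem \ref{T1} still applies, but (\ref{KP}) does not, and we leave the evaluation of that edge profile open.
\end{remark}

\end{document}
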